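\documentclass[a4paper,10pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,stmaryrd,tikz,hyperref}
\usepackage[margin=3cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\ball}{\mathbb{B}}
\newcommand{\sphere}{\mathbb{S}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\CC}{\mathrm{CC}}
\newcommand{\BN}{\mathsf{BN}}
\newcommand{\Cob}{\mathsf{Cob}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Tor}{\mathrm{Tor}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Fsk}{\mathcal{F}_{\mathrm{sk}}}
\newcommand{\FKh}{\mathcal{F}_{\mathrm{Kh}}}
\newcommand{\FLee}{\mathcal{F}_{\mathrm{Lee}}}
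\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\bk}{\mathbf{k}}
\newcommand{\bl}{\mathbf{l}}
\newcommand{\br}[1]{\llbracket #1\rrbracket}
\newcommand{\Lot}{\otimes^{\mathbf{L}}}
\DeclareMathOperator*{\colim}{colim}

\title{Non-commuting exotic symmetries on the skein lasagna module}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every right-angled Artin group occurs as a group of exotic diffeomorphisms of a compact simply connected 4-manifold. The diffeomorphisms are products of Dehn twists, and they are distinguished by their action on the Khovanov skein lasagna module.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Morrison, Walker, and Wedrich \cite{MWW1} extended Khovanov--Rozansky homology to an invariant $S_0^N(X)$ of smooth oriented 4-manifolds, the skein lasagna module. Manolescu and Neithalath \cite{MN} assembled it for 2-handlebodies from the homology of cables, and Hogancamp, Rose, and Wedrich \cite{HRW} expressed the answer through a Kirby color. The equivariant theory was set up in \cite{MWW2}. Qi, Robert, Sussan, Wagner, and Wedrich \cite{QRSWW} gave it an $\mathfrak{sl}_2$-action, with the aim of extracting structure from symmetry. On the topological side, Hayden and Sundberg \cite{HS} detected exotic surfaces with Khovanov homology, and Ren and Willis \cite{RW} detected exotic 4-manifolds with $S_0^2$.

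The skein lasagna module has a second source of symmetry, since it is a linear representation of the smooth mapping class group. For $X$ compact and simply connected, the least understood part of that group is the Torelli group
\[
\Tor(X)=\ker\big(\pi_0\Diff_\partial(X)\to\pi_0\mathrm{Homeo}_\partial(X)\big),
\]
whose non-trivial elements are the \emph{exotic diffeomorphisms}. Ruberman \cite{Ru} found the first ones. They are now known on contractible manifolds \cite{KMT} and on Milnor fibers \cite{KLMM}; see \cite{Ko} for a survey and \cite{KPT} for recent work on $\sphere^4$. These results use gauge theory for families, which produces large abelian quotients. For instance, $\Tor(X)$ can surject onto $\ZZ^\infty$ \cite{BT}, and for contractible $X$ it can have subgroups with abelianization $\ZZ^m$ \cite{KMPW}. We know of no example in the literature of two elements of $\Tor(X)$ that fail to commute, nor of an exotic diffeomorphism detected by link homology.

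In this work, we show that Torelli groups can be very far from abelian. Let $\Gamma$ be a finite connected simple planar graph with vertices $1,\dots,n$. Its Coxeter group $W_\Gamma$ is generated by involutions $s_i$, where $s_is_j$ has order $3$ if $i$ and $j$ are adjacent and order $2$ otherwise. Take one unknot for each vertex and one clasp for each edge, as specified in Section~\ref{sec:plumb}. Attaching $(-2)$-framed 2-handles to $\ball^4$ along this link gives a simply connected 4-manifold $X_\Gamma$. It contains spheres $S_1,\dots,S_n$ of square $-2$, with Dehn twists $\tau_1,\dots,\tau_n$.

\begin{thm}\label{thm:coxeter}
The assignment $s_i\mapsto\tau_i$ defines an injective homomorphism $W_\Gamma\to\pi_0\Diff_\partial(X_\Gamma)$. It remains injective if isotopies are allowed to move the boundary, and the resulting action of $W_\Gamma$ on $S_0^2(X_\Gamma;\mathbb{F}_2)$ is faithful.
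\end{thm}

For bipartite $\Gamma$, injectivity is visible on $H_2(X_\Gamma)$. When $\Gamma$ has odd cycles, a large Coxeter group may act on homology through a finite quotient. This leads to the main application.

\begin{thm}\label{thm:raag}
Every finitely generated right-angled Artin group embeds in $\Tor(X_\Gamma)$ for some $\Gamma$. For the complete graph $K_4$, where $b_2=4$, the Torelli group contains the fundamental group of a hyperbolic 3-manifold of finite volume.
\end{thm}

In particular, Torelli groups need not be solvable or amenable.

\begin{cor}\label{cor:main}
\begin{enumerate}
\item There is a compact contractible 4-manifold $C$ such that $\pi_0\Diff_\partial(C)$ contains a free group of rank two.
\item There is a simply connected Stein domain with $b_2=3$ that contains infinitely many Lagrangian spheres which are topologically isotopic, but pairwise not smoothly isotopic.
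\end{enumerate}
\end{cor}

The Dehn twists are supported in a submanifold $N_\Gamma\subset X_\Gamma$ with free fundamental group. There $W_\Gamma$ acts faithfully on homology with coefficients in a local system $\epsilon$. This local system does not extend over $X_\Gamma$ when $\Gamma$ has an odd cycle. We prove that the twisted homology class of a $(-2)$-sphere in $N_\Gamma$, up to sign, is nevertheless invariant under smooth isotopy in $X_\Gamma$ (Theorem~\ref{thm:detect}). The link between the two manifolds is an equivariant Khovanov theory in which $\epsilon$ acts through the symmetry $x\mapsto E_1-x$. One specialization of this theory sees twisted homology, and another is the usual theory of $X_\Gamma$. An estimate on a derived Kirby color shows that the second specialization loses nothing in the degree where $(-2)$-spheres live. The $\mathfrak{sl}_2$-action of \cite{QRSWW} is not used.

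Several ingredients are adapted from earlier work. The estimate in Section~\ref{sec:plumb} refines Ng's Thurston--Bennequin bound \cite{Ng}, and it uses a cocycle modeled on Plamenevskaya's class \cite{Pl}. Infinite twists serve as projectors, following Rozansky \cite{Ro}; see also \cite{CK}. The category in Section~\ref{sec:kirby} is a model for the derived horizontal trace of Gorsky, Hogancamp, and Wedrich \cite{GHW}. Keating \cite{Ke} obtained free groups from Dehn twists in the symplectic category, where each twist has infinite order. Smoothly, each twist has order two.

All our manifolds have non-empty boundary. We do not know whether Theorem~\ref{thm:raag} has an analogue for closed manifolds.

Section~\ref{sec:hom} fixes the homological algebra. Section~\ref{sec:link} introduces twisted link homology. Section~\ref{sec:plumb} defines $X_\Gamma$ and bounds the homology of cables of its attaching link. Section~\ref{sec:kirby} treats the derived Kirby color, and Section~\ref{sec:lasagna} applies it to surfaces. Theorem~\ref{thm:coxeter} is proved in Section~\ref{sec:twists}, and the remaining statements in Section~\ref{sec:examples}.

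\subsection{Conventions}
We set $\Bbbk=\mathbb{F}_2$ and $R=\Bbbk[E]$. In the notation of \cite{QRSWW} this means $N=2$, $E_1=E$ and $E_2=0$. Tensor products are over $R$.

Complexes carry a homological degree $h$ and a quantum degree $q$, both in $\frac12\ZZ$. Differentials have bidegree $(1,0)$ and $E$ has bidegree $(0,2)$. The word \emph{degree} alone refers to the integer $d=h+q$, and $\HH^d$ is cohomology in that degree. We write
\[
C\ge m\quad\text{if}\quad \HH^d(C)=0\text{ for all }d<m.
\]
The symbol $C\langle j\rangle$ denotes any shift of the bigrading that raises $d$ by $j$.

For $\bk\in\NN^n$ we put $|\bk|=\sum_i k_i$, and $\le$ is the componentwise order. Manifolds and isotopies are smooth unless stated otherwise.

\section{Homological background}\label{sec:hom}

Our dg categories are $R$-linear, with morphism complexes that are free over $R$. Left modules are covariant and right modules are contravariant. Modules are regarded as objects of the derived category, and the colimit of a sequence is its homotopy colimit.

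For a right module $Q$ and a left module $F$ over $\cT$, the derived tensor product $Q\Lot_{\cT}F$ is exact and commutes with colimits in each variable. One has $\cT(-,Y)\Lot_\cT F\simeq F(Y)$. Classes $w\in\HH Q(Y)$ and $v\in\HH F(Y)$ determine a class $w\otimes v$ in its cohomology, and $wf\otimes v=w\otimes fv$ for closed morphisms $f$.

Let $\cC$ be a $q$-graded category and $B(T,T')$ a dg bimodule, contravariant in $T$ and covariant in $T'$. The \emph{Hochschild complex} $\CC(\cC;B)$ is the normalized total complex of the simplicial object with $r$-simplices
\[
\bigoplus_{T_0,\dots,T_r}B(T_0,T_r)\otimes\cC(T_r,T_{r-1})\otimes\cdots\otimes\cC(T_1,T_0),
\]
shifted by $-r$ in homological degree. It is Morita invariant, exact in $B$, and compatible with colimits of sequences. For a left module $V$ and a complex $Y$ over $\cC$, the bar resolution gives
\begin{equation}\label{eq:yoneda}
\CC\big(\cC;\,\cC(-,Y)\otimes V(-)\big)\xrightarrow{\ \simeq\ }V(Y).
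\end{equation}

\begin{lem}\label{lem:CCpos}
Suppose that the morphism spaces of $\cC$ have $R$-bases consisting of identities and of elements of degree at least $1$. If $B(T,T')\ge m$ for all $T,T'$, then $\CC(\cC;B)\ge m$.
\end{lem}

\begin{proof}
Filter by $r$. Identities vanish in the normalized complex, so each of the $r$ factors from $\cC$ has degree at least $1$. This makes up for the shift by $-r$. Each graded piece is therefore a sum of complexes $B(T,T')\langle j\rangle$ with $j\ge0$.
\end{proof}

\section{Twisted link homology}\label{sec:link}

\subsection{Dotted cobordisms}
Let $\Pi\subset\mathbb{R}^2$ be a compact connected subsurface and $\epsilon$ a local system on $\Pi$ with fiber $\ZZ$. An \emph{$\epsilon$-orientation} of a manifold mapping to $\Pi$ is an isomorphism between its orientation system and the pullback of $\epsilon$. The opposite of $o$ is written $\bar o$.

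\begin{dfn}
The objects of $\Cob(\Pi,\epsilon)$ are closed 1-manifolds in $\Pi$. Morphisms are $R$-linear combinations of isotopy classes of dotted cobordisms in $\Pi\times[0,1]$. Each dot is labeled by a local $\epsilon$-orientation $o$ of the cobordism and is written $x_o$. The relations are as follows.
\begin{itemize}
\item A sphere component without dots equals $0$, and one with a single dot equals $1$.
\item $x_o+x_{\bar o}=E$ and $x_ox_{\bar o}=0$.
\item If a compressible neck of $S$ is $\epsilon$-oriented by $o$, then $S=(x'_o+x''_{\bar o})S'$. Here $S'$ is the compressed surface, and $x'$, $x''$ lie on its two new disks.
\end{itemize}
The quantum degree of $S$ is $-\chi(S)+2\,\#\{\text{dots}\}$.
\end{dfn}

Over a disk we also allow tangles, and add half the number of endpoints to the degree. There a trivialization of $\epsilon$ and a checkerboard coloring orient every cobordism. This identifies our category with Bar-Natan's dotted category \cite{BN} for the Frobenius algebra $R[x]/(x^2-Ex)$. In particular its morphism spaces have bases of disks with at most one dot each. Also, a circle bounding a disk in $\Pi$ can be \emph{delooped}, that is, replaced by $\emptyset\langle-1\rangle\oplus\emptyset\langle1\rangle$. We call such circles \emph{inessential}.

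We use three functors from $\Cob(\Pi,\epsilon)$ to $R$-modules.
\begin{itemize}
\item $\Fsk(C)=\Hom(\emptyset,C)$ is a twisted form of the Bar-Natan skein module \cite{AF}.
\item $\FKh$ forgets $\Pi$ and the labels of dots, sets $E=0$, and applies the TQFT of $\Bbbk[x]/(x^2)$.
\item $\FLee(C)$ is the $\Bbbk$-span of the $\epsilon$-orientations of $C$, with $E=1$. A cobordism sends $o$ to the sum of the outgoing boundaries of its $\epsilon$-orientations that extend $o$ and agree with all dots. This functor has no quantum grading.
\end{itemize}
The relations hold for $\FLee$ because a sphere has two $\epsilon$-orientations, and because $x'_o+x''_{\bar o}$ is $1$ if the two disks are oriented compatibly and $0$ otherwise. Applying a cobordism to $1$ gives natural transformations
\[
\FKh\longleftarrow\Fsk\longrightarrow\FLee .
\]

\begin{lem}\label{lem:skein}
If $C$ has $c$ inessential circles, then $\Fsk(C)\ge-c$. If all circles of $C$ are inessential, then the part of degree $-c$ is spanned by the standard undotted disks.
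\end{lem}

\begin{proof}
Sphere components can be removed. Every other component has $\chi\le0$, unless it is a disk bounded by an inessential circle. This gives the bound. For the second claim, deloop $C$ and note that $\Fsk(\emptyset)$ is spanned over $R$ by the empty surface. Indeed, closed surfaces in the handlebody $\Pi\times[0,1]$ compress to spheres.
\end{proof}

\subsection{Link cobordisms}
A diagram $D$ in $\Pi$ determines a complex $\br D$ over $\Cob(\Pi,\epsilon)$. Each crossing contributes a saddle $D_0\to D_1$, with its terms in bidegrees $(-\frac12,\frac12)$ and $(\frac12,-\frac12)$. As in the $\mathfrak{gl}_2$ convention, $D_1$ is the oriented resolution of a positive crossing. The complex does not depend on an orientation, and no resolution is shifted in total degree.

A movie $F$ of diagrams in $\Pi$ gives a chain map $\br F$ by the local formulas of \cite{BN}. We use the following facts, in which no signs arise over $\Bbbk$.
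\begin{itemize}
\item[(F1)] Reidemeister II and III moves give homotopy equivalences of bidegree $(0,0)$. Adding a negative kink shifts the homotopy type by $(-\frac12,\frac32)$, and adding a positive kink shifts it by the opposite amount. An oriented movie from $\emptyset$ to a diagram of writhe $w$ thus has degree $-\chi(F)-w$.
\item[(F2)] Over a disk, isotopic dotted tangle cobordisms give homotopic maps.
\item[(F3)] A homotopy equivalence of bidegree $(0,0)$ between the complexes of two braids is unique up to homotopy.
\end{itemize}
Without dots, (F2) is \cite[Theorem 4]{BN}. A dot $x_o$ slides through a crossing, keeping its label, with the reverse saddle as a homotopy. Dots can therefore be moved away from any Reidemeister move, which gives the dotted statement. Fact (F3) holds because braid complexes are invertible and the degree zero endomorphisms of the trivial braid form $\Bbbk$.

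The next statement is the twisted form of \cite[Proposition 4.1]{Ra}. We follow the local argument of \cite{BNM}.

\begin{prop}\label{prop:lee}
The cohomology of $\FLee\br D$ has a basis $\{\mathfrak s_o\}$ indexed by the $\epsilon$-orientations of $D$. A dot acts on $\mathfrak s_o$ by $1$ if its label agrees with $o$, and by $0$ otherwise. A movie $F$ from $\emptyset$ to $D$ sends $1$ to $\sum_o\mathfrak s_{o|_D}$, where $o$ runs over the $\epsilon$-orientations of $F$.
\end{prop}

\begin{proof}
Dots on the edges of $D$ act as commuting idempotent chain maps. They split the complex into summands indexed by $\epsilon$-orientations of the edges. A summand vanishes unless two edges enter and two leave at every crossing. If the entering edges are opposite at some crossing, then the saddle there is an isomorphism and the summand is acyclic. The remaining summands correspond to $\epsilon$-orientations $o$ of $D$, and each is spanned by the oriented resolution $\mathfrak s_o$.

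Births, deaths and saddles act on this basis by summing over extensions of orientations, by the definition of $\FLee$. A Reidemeister move gives an isomorphism that commutes with dots outside its disk. It therefore sends $\mathfrak s_o$ to the generator of the corresponding orientation.
\end{proof}

\subsection{Infinite twists}
Let $\BN(a,b)$ be the category of flat tangles with $a$ left and $b$ right endpoints and dotted cobordisms, for trivial $\epsilon$. We regard flat tangles as words in elementary cups and caps, so that concatenation is strictly associative. It is written from left to right. The reflection $T^\vee$ is a two-sided dual of $T$. We put $\BN(\ba,\bb)=\bigotimes_i\BN(a_i,b_i)$ and denote its identity tangles by $1_\ba$. A \emph{turnback} is an arc with both ends on the same side.

A braid generator has complex $\sigma_j=(e_j\to1)$, where $e_j$ is the cup-cap tangle. We shift the complex of a positive braid word $\beta$, without changing total degree, so that its identity resolution lies in bidegree $(0,0)$. Then $\beta$ lives in $h\le0$, and there is an inclusion $\eta\colon1\to\beta$. Let $\theta_k=(\sigma_1\cdots\sigma_{k-1})^k$ and $\theta_\bk=(\theta_{k_1},\dots,\theta_{k_n})$. We write $P_\bk$ for the union of
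\[
1_\bk\subset\theta_\bk\subset\theta_\bk^2\subset\cdots .
\]

\begin{lem}\label{lem:turnback}
If $T\in\BN(\ba,\bk)$ has a turnback on the right, then $T\theta_\bk^s\to T\theta_\bk^{t}$ is null-homotopic for $t\gg s$. Hence every additive functor, extended by direct sums, takes $TP_\bk$ to an acyclic complex. The same holds for $P_\bk T$ if $T$ has a turnback on the left.
\end{lem}

\begin{proof}
This is Rozansky's argument \cite{Ro}. It suffices to treat an elementary cup $u\in\BN(k-2,k)$. The tangle $u\theta_k$ is isotopic to $\theta_{k-2}u$, and its writhe is smaller by $2$. By (F1) and our normalization, $u\theta_k^t$ is homotopy equivalent to a complex in homological degrees at most
\[
t\left(\tfrac12(k-2)(k-3)-1-\tfrac12k(k-1)\right)=-2t(k-1).
\]
For large $t$ this lies below every term of $u\theta_k^s$.
\end{proof}

For infinite twists, the following estimate is contained in Hogancamp's description of the endomorphisms of projectors \cite{Ho}.

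\begin{lem}\label{lem:gap}
Let $\beta$ be a positive braid word on $k$ strands. In degrees $d\le1$, the cohomology of $\Hom(1_k,\beta)$ is one-dimensional and spanned by $\eta$. The same holds after setting $E=0$.
\end{lem}

\begin{proof}
The class of $\eta$ is non-zero, because boundaries in $h=0$ factor through some $e_j$ and so have degree at least $2$. The complex $\Hom(1_k,\beta)$ is that of the closure of $\beta$, shifted by $k$. The claim is thus invariant under braid relations and cyclic rotation. We induct on $k$ and then on the length of $\beta$. The case $k=0$ is clear.

If $\beta$ is a reduced word for its permutation, we may assume that $\sigma_{k-1}$ occurs at most once. If it occurs, removing a positive kink identifies the complex with that of a positive braid on $k-1$ strands. If it does not, the complex is $C\oplus C\langle2\rangle$, where $C$ comes from $k-1$ strands.

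If $\beta$ is not reduced, we may assume that $\beta=\gamma\sigma_j^2$. By induction, the inclusion $\gamma\subset\gamma\sigma_j$ induces an isomorphism in degrees $d\le1$. Its quotient therefore satisfies $\Hom(1,\gamma e_j)\ge1$. The quotient of $\gamma\sigma_j\subset\beta$ is $\gamma\sigma_je_j\simeq\gamma e_j\langle1\rangle$, so it contributes only in degrees at least $2$. The claim for $\beta$ now follows from the claim for $\gamma\sigma_j$. The argument is unchanged for $E=0$.
\end{proof}

\begin{prop}\label{prop:end}
Let $B(T,T')=\Hom(T,T'P_\bk)$. Then $\CC(\BN(\bk,\bk);B)\ge0$, and its cohomology in degree $0$ is one-dimensional and spanned by $\eta\in B(1,1)$.
\end{prop}

\begin{proof}
By delooping we may restrict to the subcategory $\cC$ with one circle-free tangle from each isotopy class. Lemma~\ref{lem:CCpos} applies to $\cC$. Let $V$ be the left module that is $\Bbbk$ at $1_\bk$ and zero elsewhere, and put $B'(T,T')=\Hom(T,P_\bk)\otimes V(T')$.

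By Lemma~\ref{lem:turnback} and duality, $B$ and $B'$ are acyclic unless $T=T'=1_\bk$. There Lemma~\ref{lem:gap} describes them. Both bimodules live in $h\le0$, so they map onto their cohomology in $h=0$. Dividing further by the part of positive quantum degree, both map onto the one-dimensional bimodule $\Bbbk\eta$, with kernels that are $\ge2$. Lemma~\ref{lem:CCpos} gives
\[
\HH^d\CC(\cC;B)\cong\HH^d\CC(\cC;\Bbbk\eta)\cong\HH^d\CC(\cC;B')\qquad(d\le0),
\]
compatibly with $\eta$. By \eqref{eq:yoneda}, the last complex is $V(P_\bk)$. This equals $\Bbbk\eta$, since every other resolution of $P_\bk$ has a turnback.
\end{proof}

\section{Plumbings}\label{sec:plumb}

\subsection{Definitions}
Draw $\Gamma$ with its vertices as disjoint horizontal segments and its edges as disjoint vertical segments between them. This is possible for every planar graph \cite{RT}; compare the Mondrian diagrams of \cite{Ng}. Thicken each horizontal segment to an \emph{eye}, a disk whose boundary has one left cusp and one right cusp. Along each edge, bring the top of the lower eye close to the bottom of the upper eye, and insert the braid $\sigma_1^2$ in a small rectangle. At every crossing the strand of smaller slope is on top. The result is a Legendrian front, as in Figure~\ref{fig:front}. At each of its crossings, $D_1$ is the horizontal resolution and $D_0$ is the vertical one.

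\begin{figure}[ht]
\centering
\begin{tikzpicture}[scale=0.8]
\draw[very thick] (-0.3,0)--(3.3,0);
\draw[very thick] (0.7,0.8)--(2.3,0.8);
\draw[very thick] (1.7,1.6)--(3.3,1.6);
\draw[very thick] (-0.3,2.4)--(2.3,2.4);
\draw (0,0)--(0,2.4) (1,0.8)--(1,2.4) (3,0)--(3,1.6);
\draw (1.5,0)--(1.5,0.8) (1.9,0.8)--(1.9,1.6) (2.1,1.6)--(2.1,2.4);
\begin{scope}[xshift=6cm,yshift=0.55cm]
\draw (0,0) to[out=0,in=180] (2,0.85) to[out=0,in=180] (4,0);
\draw (0,0) to[out=0,in=180] (2,-0.55) to[out=0,in=180] (4,0);
\draw (0,1.3) to[out=0,in=180] (2,0.45) to[out=0,in=180] (4,1.3);
\draw (0,1.3) to[out=0,in=180] (2,1.85) to[out=0,in=180] (4,1.3);
\end{scope}
\end{tikzpicture}
\caption{A drawing of $K_4$, and the front for a single edge.}\label{fig:front}
\end{figure}

Round the cusps, mark a point on the bottom of each eye, and add two negative kinks next to it. We obtain a diagram $L=L_1\cup\dots\cup L_n$ whose components are unknots with blackboard framing $-2$. We orient them counterclockwise.

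Let $\Pi$ be a small regular neighborhood of the union of the eyes and rectangles. Let $\epsilon$ be trivialized on each eye, with a change of sign across each rectangle. This also trivializes $\epsilon$ along each $L_i$. Attaching 2-handles along $L\subset\Pi\times[0,1]\times\{1\}$ gives
\[
N_\Gamma=(\Pi\times[0,1]^2)\cup\text{handles}\quad\subset\quad X_\Gamma=(\ball^2\times[0,1]^2)\cup\text{handles},
\]
where $\ball^2$ is a disk containing $\Pi$.

Each $L_i$ bounds a disk in $\Pi\times[0,1]$, and these disks meet only in the clasps. Pushing them in and adding the cores gives spheres $S_i\subset N_\Gamma$ of square $-2$. They meet transversely in one point for adjacent vertices, and are disjoint otherwise. Their classes form a basis of $H_2(X_\Gamma)$. Their twisted classes $\alpha_i$ form a basis of $H_2(N_\Gamma;\epsilon)$, and coordinates in this basis are intersection numbers with the cocores.

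The two strands of a clasp are antiparallel as oriented strands, but parallel as $\epsilon$-oriented strands. For adjacent $i$ and $j$ we therefore have
\begin{equation}\label{eq:forms}
S_i\cdot S_j=-1,\qquad \alpha_i\cdot\alpha_j=+1 .
\end{equation}
Thus $H_2(N_\Gamma;\epsilon)$ is the root lattice of $W_\Gamma$, with its form negated.

\subsection{A bound for cables}
For $\bk\in\NN^n$ and $s\ge0$, let $D_{\bk,s}$ be the following front. Replace the $i$th eye by $k_i$ nested eyes, cable the clasps accordingly, and insert $\theta_{k_i}^s$ at the marked point. There are no kinks. The front has $|\bk|$ right cusps, and its crossings lie in the clasp and twist regions.

\begin{prop}\label{prop:front}
Let $D=D_{\bk,s}$. Then $\Fsk\br D\ge-|\bk|$ and $\FKh\br D\ge-|\bk|$, and the map
\[
\HH^{-|\bk|}\Fsk\br D\longrightarrow\HH^{-|\bk|}\FKh\br D
\]
is injective.
\end{prop}

\begin{proof}
We resolve the crossings one at a time, from left to right. Let $c$ be the leftmost remaining crossing.

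Suppose that the part of the diagram to the left of $c$ joins the two left ends of $c$, and that the resulting loop bounds a disk in $\Pi$. This disk contains only crossingless circles. After delooping them, we see that $c$ is a negative kink. The complex is then homotopy equivalent to that of the horizontal resolution of $c$, shifted by $\langle1\rangle$. In every other case we use the filtration whose subcomplex is the horizontal resolution and whose quotient is the vertical one.

This procedure builds $\br D$ from complexes $C\langle j\rangle$, where $C$ is a complete resolution and $j\ge0$. Consider the rightmost point of a circle of such a $C$. If it comes from the vertical resolution of a crossing, then the circle is the loop at that crossing, and it is essential by our rule. So the rightmost point of every inessential circle is a right cusp of $D$. There are at most $|\bk|$ such circles, and Lemma~\ref{lem:skein} gives $\Fsk\br D\ge-|\bk|$. Running the same procedure in $\ball^2$ gives $\FKh\br D\ge-|\bk|$.

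We claim that only the all-horizontal resolution $C_0$ can occur with $|\bk|$ inessential circles. Suppose $C$ has that many. Then each of them contains exactly one right cusp of $D$. Pick a point $p_i$ inside the innermost copy of the $i$th eye. Call an arc from $p_i$ to $\partial\Pi$ a \emph{spoke} if it crosses $D$ in exactly $k_i$ points. One spoke passes through the right cusps of the $i$th eye. Each of the $k_i$ circles through those cusps meets it once, and so encloses $p_i$. These circles must then meet every spoke from $p_i$, and each meets it exactly once.

There is a spoke from $p_i$ just to the left of each clasp or twist region on the $i$th eye. Hence the strands entering any such region from the left lie on pairwise distinct circles of $C$. The leftmost vertical resolution in a region would join two of these strands, so there is none. This proves the claim.

The resolution $C_0$ is a subcomplex of $\br D$. At each crossing its two strands lie on different circles, so the procedure reaches it without meeting a kink. By the claim, $\Fsk(\br D/C_0)\ge-|\bk|+1$. By Lemma~\ref{lem:skein}, $\HH^{-|\bk|}\Fsk\br D$ is therefore spanned by the class $v$ of the undotted disks on $C_0$.

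Let $\psi\colon\FKh\br D\to\Bbbk$ take the coefficient of $1\otimes\dots\otimes1$ at $C_0$. Every differential into $C_0$ splits a circle, and the comultiplication of $\Bbbk[x]/(x^2)$ has no term $1\otimes1$. So $\psi$ vanishes on boundaries. Since $\psi(v)=1$, the map is injective.
\end{proof}

\section{Derived Kirby color}\label{sec:kirby}

\subsection{The category of cables}
In this section, $L$ may be any oriented link diagram in $\Pi$ with one marked point on each component and a trivialization of $\epsilon$ along each component. We view $L$ as an oriented graph whose vertices are the crossings and the marked points.

An \emph{input of level $\ba$} is a tuple $Y=(Y_1,\dots,Y_n)$, where $Y_i$ is a bounded complex over $\BN(a_i,a_i)$. Inserting $Y_i$ at the $i$th marked point of the blackboard $\ba$-cable gives a complex $L(Y)$ over $\Cob(\Pi,\epsilon)$. Labels of dots are transported using the given trivializations. We shall make $L(Y)$ functorial at the chain level. As in \cite{EH}, the coherence comes from morphism complexes whose cohomology lies in a single homological degree.

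Let $\xi$ denote the complex of a cabled crossing, with any numbers of strands. For a pair $T=(T_1,T_2)$ of flat tangles, one on each cable, let $\xi T$ and $T\xi$ be the results of attaching them at the outgoing and at the incoming ends. Sliding them through the crossing gives a homotopy equivalence $\rho_T\colon\xi T\to T\xi$ of bidegree $(0,0)$. By (F2), for $t\colon T\to T'$ we have
\begin{equation}\label{eq:slide}
\rho_{T'}\circ\xi t\simeq t\xi\circ\rho_T,\qquad \rho_{TS}\simeq T\rho_S\circ\rho_TS .
\end{equation}
Since $\xi$ is invertible, $t\mapsto t\xi\circ\rho_T$ identifies $\Hom(T_1,T_1')\otimes\Hom(T_2,T_2')$ with the cohomology of $\Hom(\xi T,T'\xi)$. In particular this cohomology lies in $h=0$. Let $\Hom^{\le0}$ be the subcomplex consisting of all terms with $h<0$ and the cycles with $h=0$. Passing to cohomology gives a quasi-isomorphism
\[
\pi\colon\Hom^{\le0}(\xi T,T'\xi)\longrightarrow\Hom(T_1,T_1')\otimes\Hom(T_2,T_2').
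\]
By \eqref{eq:slide}, $\pi$ is strictly a map of bimodules and strictly respects concatenation.

Fix inputs $Y$ and $Y'$ of levels $\ba$ and $\bb$. Let $\cC$ be the tensor product, over the edges of $L$, of one copy of $\BN(a_i,b_i)$ for each edge of $L_i$. For $T\in\cC$ and a vertex $v$, let $T_v^{\mathrm{in}}$ and $T_v^{\mathrm{out}}$ be the tangles on the incoming and outgoing edges. Put $Y_v=Y_i$ at the $i$th marked point and $Y_v=\xi$ at a crossing. Define
\[
B_v(T,T')=\Hom\big(Y_vT_v^{\mathrm{out}},\,T_v^{\prime\,\mathrm{in}}Y'_v\big),
\]
with $\Hom$ replaced by $\Hom^{\le0}$ when $v$ is a crossing.

\begin{dfn}
The dg category $\cT_L$ has the inputs as objects, and
\[
\cT_L(Y,Y')=\CC\Big(\cC;\,\bigotimes_vB_v\Big).
\]
To compose two $r$-simplices, concatenate their tangles and cobordisms on each edge, and at each vertex form
\[
Y_vT^{\mathrm{out}}S^{\mathrm{out}}\xrightarrow{\,f_vS^{\mathrm{out}}\,}T^{\prime\,\mathrm{in}}Y'_vS^{\mathrm{out}}\xrightarrow{\,T^{\prime\,\mathrm{in}}g_v\,}T^{\prime\,\mathrm{in}}S^{\prime\,\mathrm{in}}Y''_v .
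\]
This operation is associative, and it is simplicial by the interchange law. The shuffle map turns it into the composition of $\cT_L$.
\end{dfn}

For the crossingless diagram $U$ of the $n$-component unlink in a disk, we get
\begin{equation}\label{eq:trace}
\cT_U(Y,Y')=\CC\big(\BN(\ba,\bb);\,\Hom(YT,T'Y')\big).
\end{equation}
This is the derived horizontal trace of \cite{GHW}. On flat tangles, its cohomology in $h=0$ is the ordinary horizontal trace. There $ST\cong TS$, by rotating the annulus \cite{BPW}.

\begin{prop}\label{prop:cable}
The assignment $Y\mapsto L(Y)$ extends to a dg functor on $\cT_L$. There is a quasi-equivalence $\cT_L\to\cT_U$ that is the identity on objects.
\end{prop}

\begin{proof}
A $0$-simplex consists of tangles $T_e$ and maps $f_v$. It acts in three steps. First apply the coevaluation $1\to T_eT_e^\vee$ on each edge. Next apply $f_v$ at each vertex. Finally apply the evaluation $T_e^\vee T_e\to1$ on each edge. The degrees of the first and last steps cancel. Simplices of positive dimension act by zero.

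The two faces of a $1$-simplex act in the same way, since they differ by moving a flat cobordism along each edge, around the two bends. So we have a chain map. It respects composition because the evaluation and coevaluation of a concatenation are the nested ones of its factors.

For the second claim, apply $\pi$ at all crossings. On a given component, list the edges $e_0,\dots,e_m$, starting at the marked point. An $r$-simplex now supplies a chain of morphisms
\[
T_{e_m,r}\to\dots\to T_{e_m,0}\to T_{e_{m-1},r}\to\dots\to T_{e_1,0}\to T_{e_0,r}.
\]
Compose it with the map $Y_iT_{e_0,0}\to T_{e_m,r}Y_i'$ at the marked point, and keep the data on $e_0$. Doing this on each component gives an $r$-simplex of \eqref{eq:trace}. The construction is simplicial and respects composition. By the Eilenberg--Zilber theorem, the Hochschild complex over $\cC$ may be formed one edge at a time. Applying \eqref{eq:yoneda} to $e_1,\dots,e_m$ shows that our map is a quasi-isomorphism.
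\end{proof}

\begin{dfn}
The \emph{derived Kirby color} is the right module $\Omega(Y)=\Hom(U(Y),\emptyset)$, pulled back from $\cT_U$ to $\cT=\cT_L$. Let $\omega_\ba\in\Omega(1_\ba)$ be the union of undotted caps, which has degree $-|\ba|$. For $\bullet\in\{\mathrm{sk},\mathrm{Kh},\mathrm{Lee}\}$, set
\[
Z_\bullet=\Omega\Lot_\cT\mathcal F_\bullet L(-).
\]
\end{dfn}

There are natural maps $Z_{\mathrm{Kh}}\leftarrow Z_{\mathrm{sk}}\to Z_{\mathrm{Lee}}$.

\subsection{A vanishing theorem}

\begin{thm}\label{thm:vanish}
Let $F$ be a left $\cT$-module. Suppose that for every $\bk$ one has $F(\theta_\bk^s)\ge|\bk|+1$ for all large $s$. Then $\Omega\Lot_\cT F\ge1$.
\end{thm}

\begin{proof}
We shall kill $\Omega$ by attaching shifts of the right modules
\[
M_\bk=\colim_s\cT(-,\theta_\bk^s).
\]
To control the shifts we use the exact functors $\mathrm{top}_\bk(Q)=\colim_sQ((\theta_\bk^s)^\vee)$, which commute with colimits. We first record three facts.

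(a) \emph{If $Q$ is acyclic at $1_\bl$ for all $\bl<\bk$, then}
\[
\mathrm{RHom}(M_\bk,Q)\simeq Q(1_\bk)\simeq\mathrm{top}_\bk(Q).
\]
Indeed, by rotation and delooping, a flat tangle of level $\bk$ with a turnback is isomorphic to a sum of shifts of some $1_\bl$ with $\bl<\bk$. So $Q$ is acyclic on it. An input is an iterated cone of its terms, and all terms of $\theta_\bk^s$ except $1_\bk$ have turnbacks. Thus $Q(\theta_\bk^s)\to Q(1_\bk)\to Q((\theta_\bk^s)^\vee)$ are quasi-isomorphisms for all $s$. The same reasoning shows that a module which is acyclic at every $1_\bl$ is acyclic.

(b) \emph{If $\bl\not\ge\bk$, then $M_\bk(1_\bl)$ and $\mathrm{top}_\bk(M_\bl)$ are acyclic.} By \eqref{eq:trace} and duality, these are Hochschild complexes with coefficients $\Hom(T,T'P_\bk)$ and $\Hom(T,P_\bk T'P_\bl)$. In both cases $T'$ has a turnback facing $P_\bk$, so Lemma~\ref{lem:turnback} applies.

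(c) \emph{One has $\mathrm{top}_\bk(\Omega)\ge-|\bk|$, $M_\bk(1_\bk)\ge0$, and $\HH^0M_\bk(1_\bk)=\Bbbk\eta$.} The first complex is $\Hom(1_\bk,P_\bk)\langle-|\bk|\rangle$, so Lemma~\ref{lem:gap} applies. The other two statements are Proposition~\ref{prop:end}.

Enumerate $\NN^n$ by non-decreasing $|\bk|$, and treat the levels in this order, starting from $\Omega$. When we reach $\bk$, assume that the current module $Q$ has two properties: it is acyclic at $1_\bl$ for all earlier $\bl$, and it was obtained from $\Omega$ by attaching shifts of $M_\bl$ for earlier $\bl$. By (a), (b) and (c),
\[
Q(1_\bk)\simeq\mathrm{top}_\bk(Q)\simeq\mathrm{top}_\bk(\Omega)\ge-|\bk|.
\]
Choose a bihomogeneous $\Bbbk$-basis $\{v_j\}$ of $\HH Q(1_\bk)$, with degrees $d_j\ge-|\bk|$. By (a) there is a map
\[
\varphi\colon\bigoplus_jM_\bk\langle d_j\rangle\longrightarrow Q
\]
that sends the $j$th copy of $\eta$ to $v_j$. On cohomology at $1_\bk$ it is surjective. By (c) it is bijective in degrees $d\le-|\bk|$, so its kernel lies in degrees at least $-|\bk|+1$.

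The cone $Q'$ of $\varphi$ therefore satisfies $Q'(1_\bk)\ge-|\bk|$, and $\HH Q(1_\bk)\to\HH Q'(1_\bk)$ is zero. By (b), $Q'$ is still acyclic at the earlier levels. We may thus repeat the step with $Q'$. The colimit of the resulting sequence is acyclic at $1_\bk$ too, and we pass to the next level. The colimit over all levels is acyclic.

Finally, for $d\ge-|\bk|$ the hypothesis gives
\[
M_\bk\langle d\rangle\Lot_\cT F\simeq\colim_sF(\theta_\bk^s)\langle d\rangle\ge1.
\]
Every step $Q\to Q'$ is therefore injective on $\HH^{\le0}(-\Lot_\cT F)$. So $\HH^{\le0}(\Omega\Lot_\cT F)$ injects into the cohomology of an acyclic complex.
\end{proof}

\subsection{The Lee specialization}
For an $\epsilon$-orientation $o$ of the cable $L(1_\ba)$, let $\gamma(o)\in\ZZ^n$ record the signed number of strands along each $L_i$.

\begin{prop}\label{prop:leeZ}
There is a decomposition $\HH Z_{\mathrm{Lee}}=\bigoplus_{\gamma\in\ZZ^n}V_\gamma$ in which $\omega_\ba\otimes\mathfrak s_o$ is a non-zero element of $V_{\gamma(o)}$, for all $\ba$ and $o$.
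\end{prop}

\begin{proof}
Since $\cT$ and $\Omega$ are free over $R$, we may set $E=1$ in both. Products of dots then split each flat tangle into summands $(T,o)$, one for each orientation. The morphism space between two such summands is $\Bbbk$ if their boundary orientations agree and is zero otherwise. Its non-zero element is an isomorphism. Hence $\BN(\ba,\bb)$ is Morita equivalent to a product of copies of $\Bbbk$. The factors are indexed by pairs of orientations $o$ of $1_\ba$ and $o'$ of $1_\bb$ with $\gamma(o)=\gamma(o')$.

By \eqref{eq:trace}, the cohomology of $\cT(1_\ba,1_\bb)$ lies in $h=0$ and has one basis element for each such pair. That element is represented by any oriented flat tangle with the given boundary. Concatenation shows that these elements multiply as matrix units. So the summands $(1_\ba,o)$ of objects of $\cT$ have endomorphism algebra $\Bbbk$. They are isomorphic when $\gamma(o)$ agrees, and orthogonal otherwise.

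These summands generate $\cT$, by the proof of (a) above. It follows that $\HH Z_{\mathrm{Lee}}$ is the direct sum of the spaces
\[
V_\gamma=\Omega(1_\ba,o)\otimes\HH\FLee L(1_\ba,o),
\]
where $(\ba,o)$ is any choice with $\gamma(o)=\gamma$. The first factor is spanned by the $o$-component of $\omega_\ba$, which is non-zero. The second is spanned by $\mathfrak s_o$, by Proposition~\ref{prop:lee}.
\end{proof}

\section{Skein lasagna module}\label{sec:lasagna}

We return to the diagram $L$ of Section~\ref{sec:plumb}. Write $\mathrm{Kh}_\ba=\HH\FKh L(1_\ba)$ for the Khovanov homology of its $\ba$-cable, and define
\[
\kappa\colon\bigoplus_\ba\mathrm{Kh}_\ba\longrightarrow\HH Z_{\mathrm{Kh}},\qquad v\mapsto\omega_\ba\otimes v .
\]
A braid $b$ on $a_i$ strands gives a cobordism $\sphere^1\times b$ along $L_i$, and we denote the induced map by $\beta(b)$. Let $\psi^{[m]}$ be induced by an annulus along $L_i$ that creates two adjacent strands and carries $m$ dots.

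\begin{lem}\label{lem:MN}
One has $\kappa\circ\psi^{[0]}=0$, $\kappa\circ\psi^{[1]}=\kappa$, and $\kappa\circ\beta(b)=\kappa$.
\end{lem}

\begin{proof}
The map $\psi^{[m]}$ is the action of a closed $0$-simplex of $\cT$. It has an elementary cup on every edge of $L_i$, the slides $\rho$ at the crossings, and $m$ dots at the marked point. Its image in $\cT_U$ is again an annulus with $m$ dots. Capping off produces a sphere with $m$ dots, which gives the first two identities.

For the third, let $b=\sigma=(e\to1)$ be a generator. We claim that $\beta(\sigma)$ is the identity plus the map induced by $\sphere^1\times e$. The latter factors through $\psi^{[0]}$, so the claim suffices. It is \cite[Proposition 9]{GLW}, and we recall why it holds over $\Bbbk$.

The movie for $\sphere^1\times\sigma$ creates $\sigma\sigma^{-1}$ on each edge of $L_i$, slides each $\sigma$ backwards through a vertex, and cancels $\sigma^{-1}\sigma$ on each edge. By (F3), the first and last steps are the coevaluation and evaluation of the complex $\sigma$. By \eqref{eq:slide} and (F3), each slide is represented by a triangular matrix with diagonal entries $\rho_e$ and $\mathrm{id}$. The evaluation pairs each term of $\sigma$ only with its own dual. Going once around $L_i$, only the two products of diagonal entries survive, and these are the two terms in the claim.
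\end{proof}

By \cite[Theorem 1.1]{MN}, the skein lasagna module of a 2-handlebody is the sum of the homologies of the oriented cables, modulo $\beta(b)v\sim v$, $\psi^{[0]}v\sim0$ and $\psi^{[1]}v\sim v$. The proof there applies to any coefficients. Over $\Bbbk$, the $\mathfrak{gl}_2$ theory agrees with Khovanov's as a functor \cite{BHPW}. Hence $\kappa$ descends to a linear map
\[
S_0^2(X_\Gamma;\Bbbk)\longrightarrow\HH Z_{\mathrm{Kh}}.
\]

Let $\Sigma\subset X_\Gamma$ be a closed oriented surface. After an isotopy it meets the $i$th handle in $a_i$ standard parallel copies of the core. The rest of $\Sigma$ is then a movie $F$ from $\emptyset$ to $L(1_\ba)$. Set
\[
\langle\Sigma\rangle=\kappa\big(\FKh\br F(1)\big)\in\HH Z_{\mathrm{Kh}}.
\]
This is the image of the lasagna class of $\Sigma$, where a non-zero normal Euler number is absorbed by an input ball containing a framed unknot, as in \cite{MWW2,RW}. The oriented cable has writhe $\Sigma\cdot\Sigma$. By (F1), the degree of $\langle\Sigma\rangle$ is therefore
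\begin{equation}\label{eq:degree}
-|\ba|-\chi(F)-\Sigma\cdot\Sigma=-\chi(\Sigma)-\Sigma\cdot\Sigma .
\end{equation}

\begin{lem}\label{lem:isotopy}
The class $\langle\Sigma\rangle$ depends only on the isotopy class of $\Sigma$ in $X_\Gamma$.
\end{lem}

\begin{proof}
This follows from the invariance of the lasagna class. It can also be seen directly, by the general position argument of \cite[Section 4]{MN}. A generic isotopy is transverse to the cocores except at finitely many moments, when a pair of intersection points appears or disappears. Between these moments, $F$ changes by isotopy and by braid cobordisms, which are handled by (F2) and Lemma~\ref{lem:MN}. When a pair appears, $F$ is tubed to a new annulus along some $L_i$. Cutting the tube shows that $v=\FKh\br F(1)$ is replaced by $\psi^{[1]}v+\psi^{[0]}v'$, where $v'$ comes from $F$ with a dot. This has the same image under $\kappa$.
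\end{proof}

A sphere in $N_\Gamma$ has two $\epsilon$-orientations. It thus has a \emph{twisted class} in $H_2(N_\Gamma;\epsilon)$, defined up to sign.

\begin{thm}\label{thm:detect}
Let $\Sigma_1,\dots,\Sigma_m\subset N_\Gamma$ be embedded spheres of square $-2$ whose twisted classes are pairwise distinct up to sign. Then the classes $\langle\Sigma_j\rangle$ are linearly independent. In particular, the spheres are pairwise non-isotopic in $X_\Gamma$, and their classes in $S_0^2(X_\Gamma;\Bbbk)$ are linearly independent.
\end{thm}

\begin{proof}
Define a left $\cT$-module $J$ by the exact triangle
\[
J\longrightarrow\Fsk L(-)\longrightarrow\FKh L(-).
\]
The $k$-cable of two negative kinks is isotopic to $\theta_k^{-2}$. With parallel orientations, the two diagrams have writhes $-2k^2$ and $-2k(k-1)$. By (F1), for $s\ge2$ there is a homotopy equivalence over $\Cob(\Pi,\epsilon)$
\[
L(\theta_\bk^s)\simeq\br{D_{\bk,s-2}}\langle2|\bk|\rangle .
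\]
By Proposition~\ref{prop:front}, both $\Fsk L(\theta_\bk^s)$ and $\FKh L(\theta_\bk^s)$ are $\ge|\bk|$, and the map between them is injective on $\HH^{|\bk|}$. So $J(\theta_\bk^s)\ge|\bk|+1$. Theorem~\ref{thm:vanish} now shows that
\begin{equation}\label{eq:inj}
\HH^0Z_{\mathrm{sk}}\longrightarrow\HH^0Z_{\mathrm{Kh}}\quad\text{is injective.}
\end{equation}

Make $\Sigma_j$ standard in the handles by an isotopy within $N_\Gamma$. Its movie $F_j$ then takes place in $\Pi$, so it defines a class
\[
z_j=\omega_{\ba_j}\otimes\Fsk\br{F_j}(1)\in\HH Z_{\mathrm{sk}}
\]
that maps to $\langle\Sigma_j\rangle$. By \eqref{eq:degree}, $z_j$ has degree $-2+2=0$.

Let $\pm\gamma_j$ be the twisted class of $\Sigma_j$. It is non-zero, since its square is $-2$. By Proposition~\ref{prop:lee}, the image of $z_j$ in $\HH Z_{\mathrm{Lee}}$ is $\omega_{\ba_j}\otimes(\mathfrak s_o+\mathfrak s_{\bar o})$, where $\gamma(o)=\gamma_j$. By Proposition~\ref{prop:leeZ}, this is a non-zero element of $V_{\gamma_j}\oplus V_{-\gamma_j}$. The $z_j$ are therefore linearly independent, and \eqref{eq:inj} finishes the proof.
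\end{proof}

\section{Dehn twists}\label{sec:twists}

An embedded sphere $S$ of square $-2$ has a Dehn twist $\tau_S$, supported in a tubular neighborhood. We recall its properties from \cite{Se1,Se2}. The smooth isotopy class of $\tau_S$ depends only on that of $S$, and $f\tau_Sf^{-1}=\tau_{f(S)}$ for orientation-preserving $f$. The square $\tau_S^2$ is smoothly isotopic to the identity within the neighborhood. Twists along disjoint spheres commute, and twists along spheres meeting transversely once satisfy the braid relation. On homology,
\[
\tau_S(y)=y+(y\cdot S)\,S .
\]
This formula also holds with local coefficients, because the neighborhood of $S$ is simply connected.

\begin{proof}[Proof of Theorem~\ref{thm:coxeter}]
The relations above show that $s_i\mapsto\tau_i=\tau_{S_i}$ is a homomorphism. Each $w\in W_\Gamma$ is represented by a diffeomorphism supported in $N_\Gamma$. By \eqref{eq:forms}, the action on $H_2(N_\Gamma;\epsilon)$ is the geometric representation of $W_\Gamma$, which is faithful \cite[Section 5.4]{Hu}. The sphere $w(S_j)\subset N_\Gamma$ has twisted class $\pm w\alpha_j$.

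Suppose that $w$ is isotopic to the identity, with the boundary allowed to move, or that $w$ acts trivially on $S_0^2(X_\Gamma;\Bbbk)$. In either case $\langle w(S_j)\rangle=\langle S_j\rangle$ for all $j$. Also $w$ acts trivially on $H_2(X_\Gamma)$. In the second case this is because the lasagna class of $S_j$ is non-zero and lies in homology degree $[S_j]$.

Theorem~\ref{thm:detect} gives $w\alpha_j=\pm\alpha_j$ for all $j$. Since $\Gamma$ is connected and $w$ preserves the form, all the signs agree. If they are negative, then $w$ makes every positive root negative, so $W_\Gamma$ is finite and $\Gamma$ is a tree. In that case $\epsilon$ is trivial and $w$ acts by $-1$ on $H_2(X_\Gamma)$, a contradiction. So the signs are positive and $w=1$.
\end{proof}

\section{Examples}\label{sec:examples}

\subsection{Line graphs of trees}
Let $\mathsf T$ be a tree with $n\ge2$ edges and with all valences at most $4$. Let $\Gamma$ be its line graph: the vertices of $\Gamma$ are the edges of $\mathsf T$, and two are adjacent when they share an endpoint. The blocks of $\Gamma$ are complete graphs on at most four vertices, so $\Gamma$ is planar. Sending each edge to the transposition of its endpoints defines a surjection $W_\Gamma\to\mathfrak S_{n+1}$. Let $G_\Gamma$ be its kernel.

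\begin{prop}\label{prop:torelli}
The Dehn twists embed $G_\Gamma$ in $\Tor(X_\Gamma)$.
\end{prop}

\begin{proof}
Color the vertices of $\mathsf T$ alternately black and white, and regard them as an orthonormal basis of $\ZZ^{n+1}$. Send the sphere of an edge to its black endpoint minus its white endpoint. By \eqref{eq:forms}, this identifies $H_2(X_\Gamma)$ with the negative of the root lattice $A_n$, and each twist acts by the corresponding transposition. So $G_\Gamma$ acts trivially on $H_2(X_\Gamma)$.

Let $X$ be compact and simply connected, with connected boundary. By Orson and Powell \cite[Theorem A]{OP}, a homeomorphism $f$ fixing $\partial X$ is topologically isotopic to the identity relative to $\partial X$ if and only if its variation
\[
H_2(X,\partial X)\to H_2(X),\qquad[y]\mapsto[y-f(y)],
\]
vanishes. For $f\in G_\Gamma$, the variation vanishes on the image of $H_2(X_\Gamma)$. That image has finite index, because the form is non-degenerate. The target is torsion-free, so the variation is zero. Injectivity is Theorem~\ref{thm:coxeter}.
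\end{proof}

\subsection{Right-angled Artin groups}
For a finite graph $\Lambda$, let $A(\Lambda)$ have one generator for each vertex, where two generators commute when the vertices are \emph{not} adjacent. Let $C(\Lambda)$ be the quotient in which the generators are involutions.

\begin{proof}[Proof of the first part of Theorem~\ref{thm:raag}]
By Kim and Koberda \cite[Theorem 1]{KK}, every finitely generated right-angled Artin group embeds in $A(\Lambda)$ for some finite tree $\Lambda$. Let $\Lambda^+$ be obtained by attaching a new leaf $v'$ to each vertex $v$. By Davis and Januszkiewicz \cite{DJ}, the map $v\mapsto vv'$ embeds $A(\Lambda)$ in $C(\Lambda^+)$.

Choose a root of $\Lambda^+$. For each vertex $v$ with $c$ children, take a path $I_v$ with $c+1$ edges. Glue the initial endpoints of the paths of the children to the $c$ distinct interior vertices of $I_v$. This gives a tree $\mathsf T$ with valences at most $3$. Let $\Gamma$ be its line graph.

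The edges of $I_v$ span a subdiagram of type $A$, so $\gamma_v=\sum_{e\subset I_v}\alpha_e$ is a root and its reflection lies in $W_\Gamma$. The $\gamma_v$ are linearly independent. For $u\ne v$, one has $\gamma_u\cdot\gamma_v=2$ if $u$ and $v$ are adjacent in $\Lambda^+$, and $\gamma_u\cdot\gamma_v=0$ otherwise. The reflections therefore define a homomorphism $C(\Lambda^+)\to W_\Gamma$. It is injective, because the action on the span of the $\gamma_v$ is the geometric representation of $C(\Lambda^+)$.

Thus $A(\Lambda)\subset W_\Gamma$. The $(n+1)!$-th powers of its generators lie in $G_\Gamma$. By the normal form for right-angled Artin groups, they generate another copy of $A(\Lambda)$. Now apply Proposition~\ref{prop:torelli}.
\end{proof}

\subsection{The graph $K_4$}
This is the line graph of a star with four edges.

\begin{proof}[Proof of the second part of Theorem~\ref{thm:raag}]
The group $W_{K_4}$ is the reflection group of the regular ideal tetrahedron in hyperbolic 3-space, whose dihedral angles are $\pi/3$. Each of its finite subgroups is conjugate into some $\langle s_i,s_j\rangle\cong\mathfrak S_3$, and these subgroups inject into $\mathfrak S_5$. So $G_{K_4}$ is torsion-free of index $120$. It is the fundamental group of a hyperbolic 3-manifold made of $120$ regular ideal tetrahedra. By Proposition~\ref{prop:torelli} it embeds in $\Tor(X_{K_4})$.
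\end{proof}

To pass to a contractible manifold we use two known results, for a compact simply connected $X$. First, two homologous spheres in $X$ with simply connected complements and non-characteristic class become isotopic in $X\#(\sphere^2\times\sphere^2)$ \cite{AKMRS}. Second, finitely many diffeomorphisms of $X$ that become isotopic to the identity in $X\#(\sphere^2\times\sphere^2)$ can be isotoped to have support in a single compact contractible codimension zero submanifold \cite[Theorem 1.1 and Section 4]{KMPW}.

\begin{proof}[Proof of Corollary~\ref{cor:main}(1)]
Let $X=X_{K_4}$ and $G=G_{K_4}$. Form $X'=X\#(\sphere^2\times\sphere^2)$ away from the supports of the $\tau_i$, so that $W_{K_4}$ maps to $\pi_0\Diff_\partial(X')$.

Each $S_i$ meets another sphere of even square in one point. Its complement is therefore simply connected, and its class is not characteristic. For $g\in G$, the homologous spheres $S_i$ and $g(S_i)$ are thus isotopic in $X'$, and $g\tau_ig^{-1}=\tau_i$ there. So $G$ has central image in the image of $W_{K_4}$, and $[G,G]$ maps trivially to $\pi_0\Diff_\partial(X')$.

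The lattice $G$ contains a free group of rank two, and hence so does $[G,G]$. Choose free generators $f_1,f_2$ of such a subgroup of $[G,G]$, and isotope them to be supported in a compact contractible $C\subset X$. Any relation between their restrictions in $\pi_0\Diff_\partial(C)$ would also hold in $\pi_0\Diff_\partial(X)$. So the restrictions generate a free group.
\end{proof}

\subsection{The graph $K_3$}
This is the line graph of a star with three edges. The group $W_{K_3}$ is the affine Weyl group of type $\widetilde A_2$, and $G_{K_3}$ has index $24$ in it.

\begin{proof}[Proof of Corollary~\ref{cor:main}(2)]
Each component of the front in Section~\ref{sec:plumb} is a standard Legendrian unknot, with Thurston--Bennequin number $-1$. Since the framings are $-2$, the manifold $X_{K_3}$ is a Stein domain \cite{Go}. The standard Lagrangian disk bounded by the $i$th component, together with the core of the handle, is a Lagrangian sphere isotopic to $S_i$. Each $\tau_i$ is thus isotopic to a symplectomorphism, and every $w(S_1)$ is isotopic to a Lagrangian sphere.

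For $w\in G_{K_3}$ these spheres are topologically isotopic, by Proposition~\ref{prop:torelli}. The orbit of $\alpha_1$ under $W_{K_3}$ is infinite, and hence so is its orbit under the finite index subgroup $G_{K_3}$. By Theorem~\ref{thm:detect}, the spheres fall into infinitely many smooth isotopy classes.
\end{proof}

\end{document}
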